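\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\RR{\mathbb R}
\def\TT{\mathbb T}
\def\AG{\mathcal A_G}
\def\VV{\mathcal V}
\def\EE{\mathcal E}
\def\OO{\mathcal O}
\def\NN{\mathcal N}
\def\eps{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[The smallest scale on the Navier--Stokes attractor]{On the smallest scale on the attractor of the two-dimensional Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the exponent of the smallest scale on the global attractor of the two-dimensional periodic Navier--Stokes equations. In terms of the Grashof number $G$, the known analyticity estimates reach the length $G^{-1/2}$, up to a logarithm, whereas the Kraichnan length is at least of order $G^{-1/3}$. We prove that the exponent $1/2$ cannot be improved, even for a fixed, time independent force which is a single Taylor--Green mode. More precisely, for every $\eps>0$ there is such a force for which the $k$-th derivatives of the vorticity reach the size $G^{1+k/2-\eps}$ on the attractor, for every $k\ge1$. They never exceed $G^{1+k/2}$ by more than a power of $\log G$. The small scale is created by an instability whose growth rate is much smaller than the strain at the stagnation points of the laminar flow.
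\end{abstract}

\subjclass[2020]{35Q30, 35B41, 76E09, 76F02}
\keywords{Navier--Stokes equations, global attractor, radius of analyticity, dissipation length, Taylor--Green vortex, Melnikov integral.}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A viscous fluid which is stirred at a large scale develops structure at finer and finer scales, until viscosity stops the process. The length at which this happens sets the resolution needed to compute the flow. In two dimensions, the theory of Kraichnan \cite{Kraichnan} predicts this length from the mean rate of enstrophy dissipation. Its usual rigorous counterpart is the radius of spatial analyticity, which is the rate of exponential decay of the Fourier coefficients.

We write the Navier--Stokes equations on $\TT^2=(\RR/2\pi\mathbb Z)^2$, with unit viscosity, as
\begin{align}
&\partial_t\omega+u\cdot\nabla\omega-\Delta\omega=Gg,\label{eq:NS}\\
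&u=\nabla^\perp(-\Delta)^{-1}\omega,\qquad \nabla^\perp=(\partial_2,-\partial_1).\label{eq:BS}
\end{align}
The vorticity $\omega$ has zero mean, and $g$ is a {\em fixed} trigonometric polynomial of zero mean. Up to a constant factor, $G\ge2$ is the Grashof number. We denote the global attractor by $\AG$.

The enstrophy balance bounds the long time average of $\|\nabla\omega\|_{L^2}^2$ by $CG^2$. The Kraichnan length is this average raised to the power $-1/6$, so it is at least $cG^{-1/3}$. The same length appears in the bound $CG^{2/3}(1+\log G)^{1/3}$ of Constantin, Foias and Temam \cite{CFT} for the dimension of $\AG$.

The estimates of analyticity have stopped at a different exponent. Foias and Temam \cite{FT} introduced the method of Gevrey norms, which gives a radius of order $G^{-2}$, up to a logarithm. Kukavica \cite{Kukavica} improved this to $G^{-1/2}(1+\log G)^{-1/4}$. The latter agrees, up to logarithms, with the smallest scale $\|\nabla u\|_{L^\infty}^{-1/2}$ of Henshaw, Kreiss and Reyna \cite{HKR}, and with the spacing of determining nodes found by Jones and Titi \cite{JT}. The relation between the radius of analyticity and the Kraichnan length is studied in \cite{BJMT}; see also \cite{IT} for the equations with linear damping. These results leave open whether the gap between the exponents $1/3$ and $1/2$ is due to the methods or to the equations.

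In this paper we show that it is due to the equations. We use the forces
\begin{align}
g(x_1,x_2)=\sin(mx_1)\sin(nx_2),\label{eq:g}
\end{align}
with $n/m$ slightly larger than an explicit number, which is approximately $2.68$. Given $\eps>0$, one such force satisfies, for all $k\ge1$ and all large $G$,
\begin{align}
G^{1+k/2-\eps}\le\max_{\omega\in\AG}\|\nabla^k\omega\|_{L^\infty}\le C_k\,G\,(G\log G)^{k/2}.\label{eq:intro}
\end{align}
Thus $3/2$ is the optimal exponent for the vorticity gradient on the attractor. Since $\eps$ does not depend on $k$, it also follows that the radius on which the analytic norms are polynomially bounded is exactly $G^{-1/2+o(1)}$. To our knowledge, no fixed force was known to produce this exponent.

In section \ref{sec:upper} we prove the upper bound in \eqref{eq:intro}, for every $g$. This is essentially contained in \cite{HKR,Kukavica}, and we include a short proof of the form that we need.

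In section \ref{sec:lower} we prove the lower bound, which is the main result. A steady strain of order $G$ compresses a scalar to the length $G^{-1/2}$, as observed by Batchelor \cite{Batchelor}. Compression at a hyperbolic point is also the source of gradient growth for the Euler equations in \cite{Denisov,Zlatos}. In those works the initial vorticity may be chosen. On the attractor it may not, and the laminar flow driven by \eqref{eq:g} has no small scales at all, because its vorticity is constant along the separatrices. We use an instability to change this. The compression takes about $\frac12\log G$ units of time, measured by the strain, and the perturbation must remain small throughout. If it grows at the rate $\sigma$, the resulting layer therefore has relative amplitude $G^{-\sigma/2}$. This is why we work near a threshold of instability, where $\sigma$ is small. There the unstable mode is also close to a translation of the laminar flow, and this lets us evaluate the Melnikov integral \cite{Melnikov} which gives the strength of the layer.

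Several ingredients have precedents. As in Meshalkin and Sinai \cite{MS}, we restrict to an invariant set of Fourier modes and find a real eigenvalue as a zero of a scalar function. We define this function by minimization, using the separable Hamiltonian structure studied by Lin and Zeng \cite{LZ}. The instability of Taylor--Green vortices is proved by other means in \cite{CCDV}; here we need a small eigenvalue and the shape of its eigenfunction. The monotone combination of enstrophy and energy is that of \cite{Marchioro,CFT}, and the passage from weak to strong norms along a growing solution is in the spirit of \cite{BGS,Lin}.

In section \ref{sec:radius} we deduce the result on the radius of analyticity, and we describe what our theorems do not cover.

\section{Preliminaries}

We collect three standard facts. We write $\ip{\cdot}{\cdot}$ and $\|\cdot\|$ for the inner product and the norm of $L^2(\TT^2)$, and $\|\nabla^kf\|_{L^p}=\max_{|\alpha|=k}\|\partial^\alpha f\|_{L^p}$. The first fact may be found in \cite{Temam}.

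\begin{proposition}[{\bf Global attractor}]\label{prop:attr}
The system \eqref{eq:NS}--\eqref{eq:BS} is globally well-posed in $L^2$, and $\|\omega(t)\|\le\max\{\|\omega(0)\|,G\|g\|\}$. For fixed $G$, and data in a bounded subset of $L^2$, all derivatives of the solution are bounded uniformly for $t\ge1$. The attractor $\AG$ consists of the values of the solutions which are defined and bounded in $L^2$ for all $t\in\RR$. It is compact in every $C^k$.
\end{proposition}

\begin{proposition}[{\bf Advection and diffusion}]\label{prop:AD}
Let $u$ be smooth and divergence-free, with $|\nabla u|\le M$, and let $\partial_th+u\cdot\nabla h=\Delta h$. Then, with an absolute constant $C$,
\begin{align}
\|h(t)\|_{L^\infty}&\le Ce^{-t}\|h(0)\|_{L^\infty}&&\text{if $h$ has zero mean},\label{eq:Nash}\\
\|\nabla h(t)\|_{L^\infty}&\le Ct^{-1/2}\|h(0)\|_{L^\infty}&&\text{if }0<t\le1/M.\label{eq:Bern}
\end{align}
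\end{proposition}

The first bound follows from the maximum principle, the decay of the $L^2$ norm, and the $L^2\to L^\infty$ estimate of Nash \cite{Nash}, which does not depend on the drift. The second is the maximum principle for $te^{-2Mt}|\nabla h|^2+h^2/2$.

\begin{proposition}[{\bf Biot--Savart estimates}]\label{prop:BS}
Let $u$ be given by \eqref{eq:BS}, and let $\|\omega\|_{L^\infty}\le N$. Then, for all $\ell>0$,
\begin{align}
|u(x)-u(x')|&\le CN|x-x'|\big(1+\big|\log|x-x'|\big|\big),\label{eq:loglip}\\
\|\nabla u\|_{L^\infty}&\le CN\log\big(2+\|\nabla\omega\|_{L^\infty}/N\big),\label{eq:BKM}\\
\|\nabla^2u\|_{L^\infty}&\le C\big(\ell^{-1}\|\omega\|_{L^\infty}+\ell\|\nabla^2\omega\|_{L^\infty}\big).\label{eq:interp}
\end{align}
\end{proposition}

These follow by summing a Littlewood--Paley decomposition. They remain true if $-\Delta$ is replaced by $-\partial_1^2-\kappa\partial_2^2$ with a fixed $\kappa>0$.

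\section{General forces: upper bounds}\label{sec:upper}

\begin{theorem}[{\bf No structure below $G^{-1/2}$}]\label{thm:upper}
There is a constant $C=C(g)$ such that, for all $G\ge2$, $k\ge0$ and $\omega\in\AG$,
\begin{align}
\|\nabla^k\omega\|_{L^\infty}\le C^{k+1}k!\,G\,(G\log G)^{k/2}.
\end{align}
\end{theorem}

\begin{proof}
Let $b_k$ and $u_k$ be the maxima of $\|\nabla^k\omega\|_{L^\infty}$ and $\|\nabla^ku\|_{L^\infty}$ over $\AG$. Duhamel's formula from $t=-\infty$ and \eqref{eq:Nash} give $b_0\le CG$. Set $M=G+2u_1$ and $\ell=M^{-1/2}$.

We apply $\partial^\alpha$ to \eqref{eq:NS}, with $|\alpha|=k$, and treat the commutator with $u\cdot\nabla$ as a source. Duhamel's formula on an interval of length $\ell^2$ and \eqref{eq:Bern} give
\begin{align}
b_{k+1}\le C\ell^{-1}b_k+C\ell\Big(GC^k+kMb_k+\sum_{j=2}^k\binom kj u_jb_{k+1-j}\Big).\label{eq:rec}
\end{align}
For $k=0$ this implies $b_1\le CGM^{1/2}$. By \eqref{eq:BKM} we get $M\le CG\log(2+M)$, and hence $M\le CG\log G$.

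Let $B_k=\ell^kb_k/(G\,k!)$. By \eqref{eq:interp} we have $u_j\le CG\ell^{1-j}j!\,(B_{j-2}+B_j)$ for $j\ge2$. Since $G\ell^2\le1$, estimate \eqref{eq:rec} becomes
\begin{align*}
B_0\le C,\qquad B_{k+1}\le C\Big(B_k+C^k+\sum_{j=2}^k(B_{j-2}+B_j)B_{k+1-j}\Big),
\end{align*}
with $C$ independent of $k$ and $G$. By induction, the $B_k$ with $k\ge1$ are bounded by the Taylor coefficients of the solution $y(z)$, with $y(0)=0$, of
\begin{align*}
y=Cz(C+y)+\frac{Cz}{1-Cz}+C\big(z^2(C+y)+y\big)y.
\end{align*}
This solution is analytic near $z=0$, by the implicit function theorem. Hence $B_k\le C^{k+1}$ with a larger $C$, which is the claim.
\end{proof}

\section{Taylor--Green forces: lower bounds}\label{sec:lower}

Consider the function
\begin{align}
T(\lambda)=\sum_{j\ge1}\frac1{4j^2-\lambda},\qquad 8\le\lambda\le9.
\end{align}
It is increasing, and the series telescopes at $\lambda=9$, where $T(9)=1/18$. Comparing the terms with $j\ge3$ gives
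$T(8)\le-\frac14+\frac18+(\frac1{18}+\frac15-\frac17)<0$.
Thus $T$ has a unique zero $\lambda_*\in(8,9)$. We set $\kappa_*=\lambda_*-1\approx7.183$.

\begin{theorem}[{\bf Structure at the scale $G^{-1/2}$}]\label{thm:lower}
For every $\eps>0$ there is a $\delta>0$ with the following property. Let $g$ be given by \eqref{eq:g}, where $m,n$ are positive integers with $\kappa_*<n^2/m^2<\kappa_*+\delta$. Then for every $k\ge1$ and $p\in[1,\infty]$, and all sufficiently large $G$,
\begin{align}
\max_{\omega\in\AG}\|\nabla^k\omega\|_{L^p}\ge G^{\,1+\frac k2-\frac1{2p}-\eps}.
\end{align}
\end{theorem}

We first rescale the equations. Let
\begin{align*}
\kappa=\frac{n^2}{m^2},\qquad\lambda=1+\kappa,\qquad\nu=\frac{m^5\lambda^2}{nG},\qquad
A=-\partial_x^2-\kappa\partial_y^2,\qquad\Psi=-\sin x\sin y,
\end{align*}
so that $A\Psi=\lambda\Psi$. We look for solutions of the form
\begin{align}
\omega(t,x_1,x_2)=\frac G{m^2\lambda^2}\,(\lambda\Psi+w)\Big(\frac{m^2t}\nu,\ mx_1+\pi,\ nx_2\Big).\label{eq:scale}
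\end{align}
The choice $w=0$ is the laminar flow. We use the notation
\begin{align*}
\phi=A^{-1}w,\qquad v=\nabla^\perp\phi,\qquad H=1-\lambda A^{-1},\qquad
D=\nabla^\perp\Psi\cdot\nabla=-\sin x\cos y\,\partial_x+\cos x\sin y\,\partial_y.
\end{align*}
Since $v\cdot\nabla\Psi=-D\phi$ and $v\cdot\nabla\phi=0$, equation \eqref{eq:NS} takes either of the two forms
\begin{align}
\partial_tw+(D+v\cdot\nabla)Hw+\nu Aw&=0,\label{eq:wH}\\
\partial_tw+(D+v\cdot\nabla)w+\nu Aw&=\lambda D\phi.\label{eq:wS}
\end{align}
The laminar flow carries the saddle $(\pi,0)$ to the saddle $(0,0)$ along the separatrix
\begin{align}
\gamma(t)=(2\arctan e^{-t},0),
\end{align}
on which $\sin x=1/\cosh t$. The rate of strain at the saddles is $1$.

Let $\VV$ be the space of real functions in $L^2(\TT^2)$ which are odd in $x$ and invariant under the translation by $(\pi,\pi)$. It is preserved by \eqref{eq:wH}, and it is spanned by $\sin jx\cos ly$ and $\sin jx\sin ly$ with $j\ge1$, $l\ge0$ and $j+l$ even. Its continuous elements vanish on the lines $x=0$ and $x=\pi$.

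From now on $7\le\kappa\le8$. The eigenvalues $j^2+\kappa l^2$ of $A$ in $\VV$ are then $4$, $\lambda$, and numbers not less than $16$. Therefore $H$ is negative on $\sin2x$, it vanishes on
\begin{align*}
\NN=\operatorname{span}\{\sin x\sin y,\ \sin x\cos y\},
\end{align*}
and it lies between $7/16$ and $1$ on the remaining modes. The operator $D$, with domain $\{q\in\VV:Dq\in L^2\}$, is skew-adjoint. By Friedrichs' lemma, trigonometric polynomials are dense in this domain for the graph norm.

\subsection{A slow linear instability in $L^2$}

\begin{lemma}\label{lem:linear}
Let $0<\sigma_0\le1/8$. If $\kappa>\kappa_*$ is close enough to $\kappa_*$, there are $\sigma\in(0,\sigma_0)$ and $e_\pm\in\VV$ such that
\begin{align}
-DHe_\pm=\pm\sigma e_\pm,\qquad\ip{He_\pm}{e_\pm}=0,\qquad b:=\ip{He_+}{e_-}>0.\label{eq:eig}
\end{align}
Moreover, the function $\phi_+=A^{-1}e_+$ satisfies
\begin{align}
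J:=\int_\RR e^{\sigma t}\phi_+(\gamma(t))\,dt\ne0.\label{eq:J}
\end{align}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:linear}]
Let $\EE$ and $\OO$ be the closed spans of the modes $\sin jx\cos ly$ with $j,l$ both even and both odd, respectively. The operator $D$ exchanges these two classes. The operator $H$ is invertible on $\EE$, and nonnegative on $\OO$ with kernel spanned by $\sin x\cos y$.

The elements of $\EE$ are odd under the rotation $(x,y)\mapsto(\pi-x,\pi-y)$, which preserves each closed streamline in $(0,\pi)^2$. An element of $\ker D$ is constant on almost every streamline. Hence $D$ is injective on $\EE$. Consider the $\pi$-periodic sawtooth function
\begin{align*}
\chi(x)=\sum_{j\ge1}\frac{\sin2jx}j=\frac\pi2-x\qquad(0<x<\pi).
\end{align*}
Its jumps are at the zeros of $\sin x$, so $D\chi=\sin x\cos y$ in the sense of distributions. It follows that
\begin{align}
\{q\in\EE:Dq\in\NN\}=\RR\chi,\qquad\ip{H^{-1}\chi}\chi=8\pi^2\,T(\lambda).\label{eq:chi}
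\end{align}

Let $\mathcal S$ be the set of $q\in\EE$ in the domain of $D$ whose coefficient of $\sin2x$ equals $1$. For $\sigma>0$ we define
\begin{align*}
F_\sigma(q)=\ip{HDq}{Dq}+\sigma^2\ip{H^{-1}q}q,\qquad h(\sigma)=\min_{q\in\mathcal S}F_\sigma(q).
\end{align*}
Both terms of $F_\sigma$ are convex on $\mathcal S$, and there
\begin{align}
\ip{H^{-1}q}q\ge\|q\|^2-C,\qquad
\ip{HDq}{Dq}\ge\tfrac7{16}\operatorname{dist}(Dq,\NN)^2\ge\tfrac7{16}\|Dq\|^2-C\|q\|^2,\label{eq:coer}
\end{align}
with $C$ independent of $\kappa$. Thus minimizing sequences are bounded in the graph norm, and the minimum is attained. The function $h$ is concave in $\sigma^2$, hence continuous for $\sigma>0$.

If $\kappa>\kappa_*$, then $h(\sigma)>0$ for small $\sigma$. Otherwise there are $\sigma_i\to0$ and $q_i\in\mathcal S$ with $F_{\sigma_i}(q_i)\le0$. Then $\ip{H^{-1}q_i}{q_i}\le0$, so $q_i$ is bounded and $\operatorname{dist}(Dq_i,\NN)\to0$. By \eqref{eq:chi}, $q_i$ converges weakly to $\chi$. Lower semicontinuity gives $T(\lambda)\le0$, which is false.

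If $\kappa=\kappa_*$, then $F_\sigma(\chi)=0$ for every $\sigma>0$. The derivative of $F_\sigma$ at $\chi$ in the direction $\sin4x$ is $2\sigma^2\ip{H^{-1}\chi}{\sin4x}\ne0$. Hence $F_\sigma(\chi+\theta\sin4x)<0$ for some $\theta$, and this persists for $\kappa$ near $\kappa_*$. We conclude that, for $\kappa$ slightly larger than $\kappa_*$, the function $h$ has a smallest positive zero $\sigma$, and that $\sigma\to0$ as $\kappa\downarrow\kappa_*$.

Let $q$ be the minimizer at this $\sigma$. The derivative of $F_\sigma$ at $q$ vanishes in the directions tangent to $\mathcal S$. It also vanishes in the direction $q$, because $F_\sigma(q)=0$. Therefore $DHDq=\sigma^2H^{-1}q$, and
\begin{align*}
e_\pm=Dq\mp\sigma H^{-1}q
\end{align*}
satisfy $-DHe_\pm=\pm\sigma e_\pm$. Since $\EE\perp\OO$, we have $\ip{He_\pm}{e_\pm}=F_\sigma(q)=0$ and $b=2\ip{HDq}{Dq}\ge0$. If $b=0$, then $q=\chi$, which is impossible since $F_\sigma(\chi)>0$. This proves \eqref{eq:eig}.

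Finally, let $\kappa\downarrow\kappa_*$. By \eqref{eq:coer}, $q$ is bounded and $\operatorname{dist}(Dq,\NN)\le C\sigma$. As before, $q$ converges weakly to $\chi$. Since $\NN$ is finite dimensional, $Dq$ converges strongly to $D\chi$. Hence $e_+\to\sin x\cos y$ in $L^2$, and $\phi_+\to\lambda_*^{-1}\sin x\cos y$ in $H^2\subset C^{1/2}$. The difference of the last two functions vanishes on $x=0$ and $x=\pi$, so it is $o(1)e^{-|t|/2}$ at $\gamma(t)$. We obtain
\begin{align*}
J\longrightarrow\frac1{\lambda_*}\int_\RR\frac{dt}{\cosh t}=\frac\pi{\lambda_*},
\end{align*}
which proves \eqref{eq:J}.
\end{proof}

For the rest of this section we fix $\kappa$, $\sigma$ and $e_\pm$ as in Lemma~\ref{lem:linear}. Constants may depend on them, but not on $\nu$. The symbol $o(1)$ refers to $\nu\to0$. We set
\begin{align}
\Lambda=\log(1/\nu),\qquad a=\Lambda^{-2}.
\end{align}

\subsection{Nonlinear instability, uniformly in the viscosity}

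The next lemma gives an orbit on the attractor which follows $e_+$ up to the amplitude $a$. This amplitude is far larger than the viscous length $\sqrt\nu$. The proof needs neither smoothness of $e_+$ nor information on the viscous spectrum.

\begin{lemma}\label{lem:nonlinear}
For all small $\nu$ there are a solution $w$ of \eqref{eq:wH}, defined and bounded in $\VV$ for all $t\in\RR$, and a positive $C^1$ function $Z$ on $(-\infty,0]$ with $Z(0)=a$, such that uniformly for $t\le0$
\begin{align}
Z'=(\sigma+o(1))Z,\qquad\|w-Ze_+\|=o(1)Z,\label{eq:Z}
\end{align}
and
\begin{align}
\|w\|_{L^\infty}\le CZ,\qquad\|\phi/Z-\phi_+\|_{C^{1,1/2}}=o(1).\label{eq:Zinf}
\end{align}
In particular $\phi_+\in C^{1,1/2}$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:nonlinear}]
Let $Q(w)=\ip{Hw}w$. We pair \eqref{eq:wH} with $Hw$ and use $A=\lambda+AH$ to obtain
\begin{align*}
\frac12\frac d{dt}Q(w)=-\nu\lambda Q(w)-\nu\ip{AHw}{Hw}\le-\nu\lambda Q(w).
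\end{align*}
Thus the condition $Q(w)\le0$ is preserved in time.

We show that under this condition two linear functionals control $Hw$. Let $\zeta_\pm=He_\mp/b$ and $z_\pm=\ip w{\zeta_\pm}$, and write $w=z_+e_++z_-e_-+r$. Then $r$ belongs to the space $\mathcal W$ of elements which are $Q$-orthogonal to $e_+$ and $e_-$, and
\begin{align*}
Q(w)=2bz_+z_-+Q(r).
\end{align*}
The form $Q$ has only one negative direction, and $Q(e_+-e_-)<0$. Hence $Q\ge0$ on $\mathcal W$. By the Cauchy--Schwarz inequality, a null vector of $Q$ in $\mathcal W$ is $Q$-orthogonal to $\mathcal W$, hence to $\VV$, and so it lies in $\NN$. Since $H$ is a compact perturbation of the identity, it follows that $Q(r)\ge c\|Hr\|^2$ on $\mathcal W$. Therefore $Q(w)\le0$ implies
\begin{align}
\|Hr\|^2\le C|z_+z_-|,\qquad\|Hw\|\le C(|z_+|+|z_-|).\label{eq:cone}
\end{align}

The functions $\zeta_\pm$ lie in the domain of $D$, are orthogonal to $\NN$, and satisfy $HD\zeta_\pm=\pm\sigma\zeta_\pm$. We choose trigonometric polynomials $\zeta_\pm^\nu\in\VV$, orthogonal to $\NN$, which converge to $\zeta_\pm$ in the graph norm so slowly that $\sqrt a\,\|\zeta_\pm^\nu\|_{C^2}\to0$. Let $Z_\pm=\ip w{\zeta_\pm^\nu}$. Since $\operatorname{dist}(w,\NN)\le C\|Hw\|$, we have $Z_\pm=z_\pm+o(1)\|Hw\|$. As long as $Q(w)\le0$ and $\|w\|\le\sqrt a$, equation \eqref{eq:wH} and \eqref{eq:cone} give
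\begin{align}
Z_\pm'=\ip{Hw}{D\zeta_\pm^\nu+v\cdot\nabla\zeta_\pm^\nu}-\nu\ip w{A\zeta_\pm^\nu}
=\pm\sigma Z_\pm+o(1)\big(|Z_+|+|Z_-|\big).\label{eq:Zpm}
\end{align}

Now let $w$ be the solution with initial value $\theta e_+$, where $0<\theta<a/2$, so that $Q(w)\le0$. All of the following estimates are uniform in $\theta$, and hold as long as $\|w\|\le\sqrt a$. Initially $Z_+=(1+o(1))\theta$ and $Z_-=o(1)\theta$. By \eqref{eq:Zpm} the inequality $|Z_-|\le Z_+$ is preserved. Hence $Z:=Z_+$ satisfies $Z'=(\sigma+o(1))Z$, and Duhamel's formula gives $Z_-=o(1)Z$. From \eqref{eq:cone} we deduce
\begin{align*}
\|H(w-Ze_+)\|=o(1)Z.
\end{align*}
Let $P$ be the orthogonal projection onto $\NN$, and let $\eta=P(w-Ze_+)$. Then
\begin{align*}
\eta'+\nu\lambda\eta=-PDH(w-Ze_+)+(\sigma Z-Z'-\nu\lambda Z)Pe_+-P(v\cdot\nabla Hw).
\end{align*}
The operator $PD$ is bounded, and the last term is at most $C\|w\|\|Hw\|$. So the right side is $o(1)Z$. Since $Z$ grows exponentially, and initially $\eta=o(1)Z$, we get $\eta=o(1)Z$ at later times. This proves \eqref{eq:Z}. In particular $\|w\|\le CZ$, so the condition $\|w\|\le\sqrt a$ holds until $Z$ reaches $a$.

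We translate time so that $Z(0)=a$. As $\theta\to0$, with $\nu$ fixed, the initial time tends to $-\infty$. By Proposition~\ref{prop:attr}, a subsequence converges to a bounded solution on $\RR$, which inherits \eqref{eq:Z}.

This solution is bounded in $C^1$ and tends to zero in $L^2$ as $t\to-\infty$. So it tends to zero uniformly. Let $N(t)=\sup_{s\le t}\|w(s)\|_{L^\infty}$. We have $\|D\phi\|_{L^\infty}\le C\|w\|_{L^4}\le C(ZN)^{1/2}$, and the maximum principle for \eqref{eq:wS} gives
\begin{align*}
N(t)\le CN(t)^{1/2}\int_{-\infty}^tZ(s)^{1/2}\,ds\le CN(t)^{1/2}Z(t)^{1/2}.
\end{align*}
Thus $N\le CZ$. Letting $\nu\to0$ shows that $e_+\in L^\infty$, and by interpolation $w/Z\to e_+$ in $L^4$, uniformly in $t\le0$. The embedding $W^{2,4}\subset C^{1,1/2}$ now gives \eqref{eq:Zinf}.
\end{proof}

\subsection{Formation of a vorticity layer}

We next show that $w(0)$ behaves like $x^\sigma$ near the line $x=0$, down to the length
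\begin{align}
\ell=\sqrt\nu\,\Lambda.
\end{align}

\begin{lemma}\label{lem:layer}
Let $w$ be as in Lemma~\ref{lem:nonlinear}. There is a number $Z_*=\nu^{\sigma/2+o(1)}$ such that, for each fixed integer $j\ge1$ and uniformly for $|y_0|\le a$,
\begin{align}
w(0,j\ell,y_0)=\big(-\lambda\sigma J\,j^\sigma+o(1)\big)Z_*.\label{eq:layer}
\end{align}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:layer}]
Let $S=\lambda D\phi$ be the source in \eqref{eq:wS}. It vanishes on $x=0$. Hence, by \eqref{eq:Zinf},
\begin{align}
|S|\le CZ\min\{1,|x|^{1/2}\},\qquad S/Z\to\lambda D\phi_+\ \text{ uniformly}.\label{eq:S}
\end{align}
Let $W$ be a planar Brownian motion, and let $\xi_s$ be the backward stochastic trajectory
\begin{align*}
d\xi_s=-(\nabla^\perp\Psi+v)(-s,\xi_s)\,ds+\sqrt{2\nu}\,(dW^1_s,\sqrt\kappa\,dW^2_s),\qquad\xi_0=(j\ell,y_0).
\end{align*}
Since $w\to0$ uniformly as $t\to-\infty$, the Feynman--Kac formula gives
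\begin{align}
w(0,\xi_0)=\mathbb E\int_0^\infty S(-s,\xi_s)\,ds.\label{eq:FK}
\end{align}
With probability at least $1-4\exp(-\Lambda^{4/3})$ we have $|W_s|\le\Lambda^{2/3}(1+s)$ for all $s\ge0$. The complementary event contributes $o(\nu)$ to \eqref{eq:FK}. The estimates below are uniform over the paths which obey this bound, and over $y_0$.

Let $(X,Y)=\xi_s-\sqrt{2\nu}\,(W^1_s,\sqrt\kappa\,W^2_s)$ and $\epsilon_s=\sqrt\nu\,\Lambda^{2/3}(1+s)$. Then
\begin{align}
X'&=\sin X\cos Y-v_1(-s,\xi_s)+O(\epsilon_s),\label{eq:X}\\
Y'&=-\cos X\sin Y+O\big(Z(-s)+\epsilon_s\big).\label{eq:Y}
\end{align}
We introduce $\tau=\log\tan(X/2)$ and $s_j=-\log\tan(j\ell/2)$, so that $\tau=-s_j$ at $s=0$. Let $\bar s$ be the first time at which either $X=\pi/2$ or $|\tau-(s-s_j)|=1$. Then $\bar s\le s_j+1\le\Lambda$.

For $s\le\bar s$, the coordinate $X$ is comparable to $\ell e^s$. Hence
\begin{align*}
\epsilon_s/X\le C\Lambda^{-1/3}(1+s)e^{-s},
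\end{align*}
and in particular the first coordinate of $\xi_s$ lies between $X/2$ and $2X$. The function $v_1=\partial_y\phi$ vanishes on $x=0$, so \eqref{eq:loglip} and \eqref{eq:Zinf} give $|v_1(-s,\xi_s)|\le CZ(-s)\Lambda X$. Since $\cos X\ge0$, equation \eqref{eq:Y} yields
\begin{align*}
|Y|\le a+C\int_0^{\Lambda}\big(Z(-s)+\epsilon_s\big)\,ds\le Ca.
\end{align*}
Dividing \eqref{eq:X} by $\sin X$, we conclude that
\begin{align*}
\int_0^{\bar s}|\tau'-1|\,ds\le C\big(a^2\Lambda+a\Lambda+\Lambda^{-1/3}\big)=o(1).
\end{align*}
Thus $\bar s=s_j+o(1)$, and at this time $(X,Y)=(\pi/2,o(1))$. The perturbations in \eqref{eq:X}--\eqref{eq:Y} are $o(1)$ for $s\le2\Lambda$. By continuous dependence for ordinary differential equations,
\begin{align}
\xi_{s_j-t}\to\gamma(t)\qquad\text{locally uniformly in }t\in\RR.\label{eq:path}
\end{align}

We substitute $s=s_j-t$ in \eqref{eq:FK} and divide by $Z(-s_j)$. By \eqref{eq:Z}, \eqref{eq:S} and \eqref{eq:path}, the integrand converges locally uniformly to $\lambda e^{\sigma t}D\phi_+(\gamma(t))$. For $t\le1$ it is bounded by $Ce^{\sigma t/2}$, wherever the trajectory may be. For $1\le t\le s_j$ we have $X\le Ce^{-t}$, so it is bounded by $Ce^{2\sigma t-t/2}\le Ce^{-t/4}$. The integral therefore converges to
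\begin{align*}
\lambda\int_\RR e^{\sigma t}\frac d{dt}\phi_+(\gamma(t))\,dt=-\lambda\sigma J.
\end{align*}
This shows that $w(0,\xi_0)=(-\lambda\sigma J+o(1))Z(-s_j)+o(\nu)$.

Let $Z_*=Z(-s_1)$. We have $s_1=(1/2+o(1))\Lambda$ and $s_1-s_j\to\log j$. Hence \eqref{eq:Z} gives $Z_*=\nu^{\sigma/2+o(1)}$ and $Z(-s_j)/Z_*\to j^\sigma$, and \eqref{eq:layer} follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
We choose $\delta$ so that Lemma~\ref{lem:linear} applies with $\sigma_0=\min\{\eps,1/8\}$. Let $w$ be the solution of Lemma~\ref{lem:nonlinear}. By Proposition~\ref{prop:attr}, the function $\omega(0)$ given by \eqref{eq:scale} belongs to $\AG$.

Fix $k\ge1$. Since $0<\sigma<1$, the $k$-th derivative of $j^\sigma$ has no zero on $j>0$. So the $k$-th difference of $j^\sigma$ at the points $1,\dots,k+1$ is not zero. By \eqref{eq:J} and \eqref{eq:layer}, the $k$-th difference of $w(0,\cdot,y_0)$ at the points $\ell,\dots,(k+1)\ell$ is at least $c_kZ_*$ in absolute value. This difference is at most
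\begin{align*}
\ell^{k-1}\int_\ell^{(k+1)\ell}|\partial_x^kw(0,x,y_0)|\,dx.
\end{align*}
Therefore the average of $|\partial_x^kw(0)|$ over the rectangle $[\ell,(k+1)\ell]\times[-a,a]$ is at least $c_kZ_*\ell^{-k}$, with a smaller $c_k$. This quantity tends to infinity, while $\partial_x^k\Psi$ is bounded. By H\"older's inequality,
\begin{align*}
\|\partial_x^k(\lambda\Psi+w(0))\|_{L^p}\ge c_kZ_*\ell^{-k}(\ell a)^{1/p}=\nu^{\frac\sigma2-\frac k2+\frac1{2p}+o(1)}.
\end{align*}
Since $\nu$ is a fixed multiple of $1/G$ and $\sigma<\eps$, the theorem follows from \eqref{eq:scale}.
\end{proof}

\section{The radius of analyticity: the sharp exponent}\label{sec:radius}

Let $|\nabla|=(-\Delta)^{1/2}$. We measure analyticity on the attractor by the Gevrey norms of \cite{FT}, and set
\begin{align}
\Gamma(G,r)=\sup_{\omega\in\AG}\|e^{r|\nabla|}\omega\|,\qquad
\rho_N(G)=\sup\{r\ge0:\Gamma(G,r)\le G^N\}.
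\end{align}

\begin{theorem}[{\bf The exponent $1/2$ is optimal}]\label{thm:radius}
For every $g$ there are $c,C>0$ such that
\begin{align}
\Gamma\big(G,c(G\log G)^{-1/2}\big)\le CG.\label{eq:Gup}
\end{align}
If $g$ is as in Theorem~\ref{thm:lower}, for any one value of $\eps$, then for every $\beta\in[0,1/2)$
\begin{align}
\Gamma(G,G^{-\beta})\ge\exp\big(G^{1/2-\beta-o(1)}\big)\qquad\text{as }G\to\infty.\label{eq:Glow}
\end{align}
For such $g$ we therefore have $\rho_N(G)=G^{-1/2+o(1)}$ for every $N>1$.
\end{theorem}

\begin{proof}
Estimate \eqref{eq:Gup} follows from Theorem~\ref{thm:upper} by summing the exponential series.

To prove \eqref{eq:Glow}, let $0<\eta<1/2-\beta$, and fix an integer $k$ with $k\eta>1/4+\eps$. Set $r=G^{-\beta}$ and $K=G^{1/2-\eta}$, and let $P_K$ be the projection onto the frequencies of size at most $K$. For large $G$, Theorem~\ref{thm:lower} with $p=2$ gives an $\omega\in\AG$ with
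\begin{align*}
\||\nabla|^k\omega\|\ge G^{1+k/2-1/4-\eps}.
\end{align*}
On the other hand $\||\nabla|^kP_K\omega\|\le CGK^k=CG^{1+k/2-k\eta}$, which is of smaller order. The function $\xi^ke^{-r\xi}$ decreases for $\xi\ge k/r$, and $K\ge k/r$ for large $G$. Hence
\begin{align*}
1\le\||\nabla|^k(1-P_K)\omega\|\le K^ke^{-rK}\,\Gamma(G,r).
\end{align*}
Since $rK=G^{1/2-\beta-\eta}$ and $\eta$ is arbitrarily small, we obtain \eqref{eq:Glow}. The last statement follows from \eqref{eq:Gup} and \eqref{eq:Glow}.
\end{proof}

\begin{remark}
At the Kraichnan length the Gevrey norm on the attractor is at least $\exp(G^{1/6-o(1)})$. The case $k=1$, $p=2$ of Theorem~\ref{thm:lower} also shows that $\|\nabla\omega\|^2$ reaches $G^{5/2-2\eps}$ on the attractor, although its time average is at most $CG^2$.
\end{remark}

\begin{remark}
Our theorems concern bounds which are uniform on the attractor, and the orbit of Lemma~\ref{lem:nonlinear} is shown to contain the layer only at one time. We make no claim about time averaged spectra. Theorem~\ref{thm:radius} determines the exponent of the width on which the analytic extension obeys a polynomial bound. It does not locate the complex singularities, and it does not determine the power of the logarithm. Finally, the integers $m$ and $n$ in Theorem~\ref{thm:lower} depend on $\eps$, whereas a single force suffices in Theorem~\ref{thm:radius}.
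\end{remark}

\end{document}
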